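\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Boundary values of planar mappings of finite distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30C62. Secondary 30C75, 46E35.}
\keywords{David homeomorphisms, exponential distortion, boundary correspondence, quadratic differentials}

\begin{document}

\begin{abstract}
Let $h$ be a sense-preserving homeomorphism of the unit circle. We prove that $h$ extends to a homeomorphism of the disk with exponentially integrable distortion if and only if composition with $h^{-1}$ maps a logarithmic refinement of $H^{1/2}$ boundedly into $H^{1/2}$. This solves the problem of characterizing the boundary values of David homeomorphisms. We also characterize the boundary values of homeomorphisms with distortion in $L^p$, $1<p<\infty$, and determine the least dilatation of a quasiconformal extension up to a factor $8$.
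\end{abstract}

\maketitle

\section{Introduction}

Let $h$ be a sense-preserving homeomorphism of the unit circle $\T=\partial\D$. By an {\it extension} of $h$ we mean a mapping $f$ such that
\begin{itemize}
\item[(i)] $f$ is a homeomorphism of $\overline\D$ onto itself and $f=h$ on $\T$,
\item[(ii)] $f\in W^{1,1}_{loc}(\D)$,
\item[(iii)] $|Df(z)|^2\le K(z)J(z,f)$ a.e., for some measurable $1\le K(z)<\infty$.
\end{itemize}
Here $|Df|$ is the operator norm. We write $K(z,f)$ for the least possible $K$.

Beurling and Ahlfors \cite{BA} showed that $h$ has an extension with bounded distortion exactly when it is quasisymmetric. An equivalent condition uses the Dirichlet integral of the harmonic extension,
$$
\E(\varphi)=2\pi\sum_n|n|\,|\hat\varphi(n)|^2=\frac1{2\pi}\int_\T\int_\T\frac{|\varphi(x)-\varphi(y)|^2}{|x-y|^2}\,|dx|\,|dy| .
$$
It asks that $\E(\varphi\circ h^{-1})\le A\,\E(\varphi)$ for all $\varphi$; see \cite{BA}, \cite{NS}. At the other end of the scale, there is an extension with $K\in L^1(\D)$ exactly when $\E(h^{-1})<\infty$, by \cite{AIMO}.

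Between these two classes lie the {\it David homeomorphisms}, for which $e^{pK}\in L^1(\D)$ for some $p>0$. They obey a measurable Riemann mapping theorem \cite{Da}, and extending circle maps within this class is a basic step in holomorphic dynamics and in conformal welding \cite{PZ}, \cite{LMMN}. Which circle maps admit such an extension? Sufficient conditions were found by Chen, Chen and He \cite{CCH}, Sastry \cite{Sa}, Zakeri \cite{Za} and de Faria \cite{dF}. Zakeri also gave necessary conditions, which do not match the sufficient ones. The strongest result known to us is due to Karafyllia and Ntalampekos \cite{KN}. In the half-plane, put
$$
\rho(x,t)=\frac{h(x+t)-h(x)}{h(x)-h(x-t)} .
$$
They proved that the Beurling--Ahlfors extension has exponentially integrable, or $p$-integrable, distortion if and only if $\max(\rho,1/\rho)$ has the same integrability.

Other extensions can be much better. Near the origin of the upper half-plane consider
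$$
f(z)=\frac z{|z|}\exp\bigl(-\log^2|z|\bigr),\qquad K(z,f)=2\log\frac1{|z|}.
$$
This is a David homeomorphism. Yet its boundary values satisfy $\rho(x,t)\ge x^{-1/2}$ for small $x>0$ and $x/2<t<x$, so that $\rho$ is not even in $L^4$.

Our main result is a necessary and sufficient condition.

\begin{theorem}\label{david}
For a sense-preserving homeomorphism $h$ of $\T$ the following are equivalent.
\begin{itemize}
\item[(a)] $h$ has an extension with $e^{pK(\cdot,f)}\in L^1(\D)$ for some $p>0$.
\item[(b)] There is $A<\infty$ such that every trigonometric polynomial $\varphi$ satisfies
$$
\sum_n|n|\,\bigl|\widehat{\varphi\circ h^{-1}}(n)\bigr|^2\le A\sum_n|n|\log(1+|n|)\,|\hat\varphi(n)|^2 .
$$
\item[(c)] $h$ has an extension with $K(z,f)\le C\log\frac e{1-|z|}$ for some $C<\infty$.
\end{itemize}
\end{theorem}

In particular, any David homeomorphism of the disk has the same boundary values as a locally quasiconformal one. There is a similar answer for the Lebesgue classes.

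\begin{theorem}\label{lp}
Let $1<p<\infty$ and $q=2p/(p-1)$. Then $h$ has an extension with $K(\cdot,f)\in L^p(\D)$ if and only if there is $A<\infty$ such that
\begin{equation}\label{lpcond}
\E(\varphi\circ h^{-1})\le A\Bigl(\int_\T\int_\T\frac{|\varphi(x)-\varphi(y)|^q}{|x-y|^q}\,|dx|\,|dy|\Bigr)^{2/q}
\end{equation}
for every trigonometric polynomial $\varphi$.
\end{theorem}

To our knowledge no characterization was previously known in either case. The necessity of the conditions is routine, and is related to the theory of composition operators on Sobolev spaces \cite{Uk}. The work lies in constructing the extension. Both theorems come from a weighted statement, in which the distortion depends linearly on the weight.

Call a continuous integrable function $w:\D\to[1,\infty)$ {\it admissible} if there is a measurable function $\omega$ with
$$
\int_{\D\cap\partial B(x,t)}w\,ds\le\omega(t)\quad(x\in\T,\ 0<t<1),\qquad \int_0^1\frac{dt}{\omega(t)}=\infty .
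$$
Every bounded continuous $w\ge1$ is admissible. Let $\mathcal U$ be the set of real functions in $C(\overline\D)\cap W^{1,2}_{loc}(\D)$.

\begin{theorem}\label{weighted}
Let $w$ be admissible, and suppose that
\begin{equation}\label{test}
\E(u\circ h^{-1})\le\int_\D w\,|\nabla u|^2\qquad\text{for all }u\in\mathcal U .
\end{equation}
Then $h$ has an extension with $K(z,f)\le 8\,w(z)$ a.e. Conversely, if $h$ has an extension with $K(z,f)\le w(z)$, then \eqref{test} holds.
\end{theorem}

Constant weights give a quantitative form of the classical theorem. We have not seen a linear bound of this kind before.

\begin{corollary}\label{const}
If $A\ge1$ and $\E(\varphi\circ h^{-1})\le A\,\E(\varphi)$ for all $\varphi\in C(\T)$, then $h$ has an $8A$-quasiconformal extension.
\end{corollary}

The proof starts from the factorization method of Astala, Gill, Rohde and Saksman \cite[Corollary 4.4]{AGRS}. They cut the Beltrami coefficient along a hyperbolic geodesic and write a degenerate mapping as $f=g\circ F$, where $g$ is quasiconformal. A sharp classical theorem, in their case area distortion, can then be applied to $g$. We cut the coefficient at the level $w$ and apply Teichm\"uller's theorem to $g$. This identifies the best mapping with finitely many prescribed boundary values, and produces a quadratic differential $\psi$. Extremal problems with a variable dilatation bound are classical, see \cite{Ku}, \cite{Ga}, and testing a dilatation against a foliation is the idea of Kerckhoff's formula \cite{Ke}.

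The natural test function in \eqref{test} would be $\operatorname{Re}\int\sqrt\psi\,dz$, but it branches at the zeros of odd order. The main new step is to replace it by a single-valued function, with a loss independent of the number of zeros. For this we use the decomposition of a chord diagram into layers, which Gy\'arf\'as \cite{Gy} used to colour circle graphs.

Section \ref{compact} contains the energy inequality and a compactness lemma. The factorization is carried out in Section \ref{factor}, and the combinatorial lemma is proved in Section \ref{chords}. Theorems \ref{weighted}, \ref{david} and \ref{lp} are proved in Sections \ref{pfweighted}, \ref{pfdavid} and \ref{pflp}. Section \ref{refl} gives an application to quasiconformal reflections.

\section{Energy and Compactness}\label{compact}

We use the following theorem from \cite{HK}, \cite{HKO}; see also \cite[Chapter 21]{AIM}. If $f$ is a homeomorphism of finite distortion in a plane domain $\Omega$ and $K(\cdot,f)\in L^1(\Omega)$, then $f^{-1}\in W^{1,2}_{loc}$ and
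\begin{equation}\label{inverse}
\int_{f(\Omega)}|Df^{-1}|^2=\int_\Omega K(z,f).
\end{equation}

\begin{lemma}\label{necessary}
If $f$ is an extension of $h$ with $K(\cdot,f)\in L^1(\D)$, then
$$
\E(u\circ h^{-1})\le\int_\D K(z,f)\,|\nabla u|^2\qquad\text{for real }u\in C^1(\overline\D).
$$
If $K(\cdot,f)$ is also locally bounded, this holds for all $u\in\mathcal U$.
\end{lemma}

\begin{proof}
Since \eqref{inverse} holds on every open subset, $f^{-1}$ pushes the measure $|Df^{-1}|^2\,dm$ forward to $K\,dm$. The chain rule gives $\int|\nabla(u\circ f^{-1})|^2\le\int K|\nabla u|^2$, and we conclude by Dirichlet's principle. A locally quasiconformal mapping preserves $W^{1,2}_{loc}$ and the chain rule, which gives the last claim.
\end{proof}

This proves the converse part of Theorem \ref{weighted}.

Let $\mathcal F(w)$ be the class of sense-preserving homeomorphisms of $\overline\D$ that are locally quasiconformal in $\D$ and satisfy $K(\cdot,f)\le w$ a.e. As in \cite[Section 2]{AGRS}, compactness rests on \eqref{inverse}.

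\begin{lemma}\label{normal}
Let $w$ be admissible, $M_n\to M<\infty$ and $f_n\in\mathcal F(M_nw)$. Suppose that all $f_n$ agree with $h$ at three fixed points of $\T$. Then a subsequence converges uniformly to some $f\in\mathcal F(Mw)$.
\end{lemma}

\begin{proof}
Fix $x\in\T$, and let $L(t)$ be the length of $f_n(\D\cap\partial B(x,t))$. By Cauchy--Schwarz,
$$
\int_0^1\frac{L(t)^2}{\omega(t)}\,dt\le M_n\int_\D J(z,f_n)=\pi M_n .
$$
Choose $t_0$ so that $\overline B(x,t_0)$ contains at most one of the three points. Since $\omega(t)\ge ct$, the integral of $1/\omega$ diverges at $0$. So for small $\delta$ there is $t\in(\delta,t_0)$ with $L(t)$ as small as we please, uniformly in $n$. A short cross-cut cuts off a piece of $\D$ of diameter at most $CL(t)$. This piece cannot contain the images of two of the three points, so it is the image of $\D\cap B(x,t)$. Thus $(f_n)$ is equicontinuous at $x$. At interior points the same argument works with full circles, as $w$ is locally bounded.

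By \eqref{inverse} the Dirichlet integrals of the $f_n^{-1}$ are bounded. Hence the argument also applies to the inverses, with $2\pi t$ in place of $\omega(t)$. Along a subsequence both $f_n$ and $f_n^{-1}$ converge uniformly, so the limit $f$ is a homeomorphism. On each disk $B\Subset\D$ it is $M\sup_Bw$-quasiconformal. Since $w$ is continuous, $f\in\mathcal F(Mw)$.
\end{proof}

\section{Factorization and Extremal Mappings}\label{factor}

Let $E\subset\T$ be finite. A {\it polygonal differential} for $E$ is a function $\psi\not\equiv0$ that is holomorphic on $\overline\D\setminus E$, has at most simple poles on $E$, and is such that $\psi\,dz^2$ is real along $\T$. We recall Teichm\"uller's theorem for polygons, which is the symmetric case of his theorem for punctured spheres \cite{Ah2}.

\begin{theorem}[Teichm\"uller]\label{teich}
Let $\#E\ge4$. Suppose that $G$ has the least maximal dilatation $M$ among the quasiconformal self-maps of $\D$ that agree with $G$ on $E$. If $M>1$, then $\mu_G=\frac{M-1}{M+1}\,\overline\psi/|\psi|$ a.e., for some polygonal differential $\psi$ for $E$.
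\end{theorem}

Now fix an admissible $w$ and a finite $E\subset\T$ with $\#E\ge4$. Put
$$
M_E=\inf\{M\ge1:\ \text{some }f\in\mathcal F(Mw)\text{ agrees with }h\text{ on }E\}.
$$
There is a diffeomorphism that agrees with $h$ on $E$, so $M_E<\infty$. By Lemma \ref{normal} the infimum is attained.

\begin{theorem}\label{extremal}
Suppose $M=M_E>1$ and let $f$ attain the infimum. Then there is a polygonal differential $\psi$ for $h(E)$ such that, almost everywhere,
$$
K(z,f)=Mw(z)\qquad\text{and}\qquad\mu_{f^{-1}}=|\mu_{f^{-1}}|\,\overline\psi/|\psi| .
$$
\end{theorem}

\begin{proof}
Write $\nu=\mu_{f^{-1}}$ and $z'=f(z)$, so that $\frac{1+|\nu(z')|}{1-|\nu(z')|}=K(z,f)$. Let $\kappa(z')$ be the point of the segment $[0,\nu(z')]$ with
\begin{equation}\label{kappa}
\frac{1+|\kappa(z')|}{1-|\kappa(z')|}=\max\Bigl\{1,\frac{K(z,f)}{w(z)}\Bigr\}\le M .
\end{equation}
Let $G$ be a quasiconformal self-map of $\D$ with $\mu_G=\kappa$, and set $F=G\circ f$ and $g=G^{-1}$. By the composition formula for dilatations, $\log K(z,F)$ is the hyperbolic distance between $\kappa(z')$ and $\nu(z')$. These points lie on one radius, and therefore
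$$
f=g\circ F,\qquad K(z,F)=\min\{K(z,f),w(z)\},\qquad g\text{ is $M$-quasiconformal}.
$$

If $\tilde g$ is an $M'$-quasiconformal self-map of $\D$ that agrees with $g$ on $F(E)$, then $\tilde g\circ F$ belongs to $\mathcal F(M'w)$ and agrees with $h$ on $E$. Hence $M'\ge M$. Passing to inverses, we see that $G$ is extremal for its values on $h(E)$, with maximal dilatation $M$. By Theorem \ref{teich}, $\kappa=\frac{M-1}{M+1}\overline\psi/|\psi|$. Now \eqref{kappa} forces $K(z,f)=Mw(z)$, and $\nu$ has the same argument as $\kappa$.
\end{proof}

Let $\zeta=\xi+i\eta=\int\sqrt\psi\,dz$ be a local natural parameter. In this coordinate $f^{-1}$ has a positive Beltrami coefficient. So its differential is a rotation times $\operatorname{diag}(s_1,s_2)$, with $s_1/s_2=Mw$. It follows that $|\nabla(\xi\circ f)|=1/s_1$ and $J(z,\zeta\circ f)=1/(s_1s_2)$, whence
\begin{equation}\label{small}
w\,|\nabla(\xi\circ f)|^2=\frac1M\,|\psi\circ f|\,J(z,f)\qquad\text{a.e.}
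\end{equation}

\section{Crossing Chords}\label{chords}

An oriented chord $c$ is a pair $(c_-,c_+)$ of distinct points of $\T$. Let $[c]$ be the open arc that runs counterclockwise from $c_-$ to $c_+$, and put
$$
S(a,b)=\chi_{[a]}(b_+)-\chi_{[a]}(b_-).
$$
Suppose the four endpoints are distinct. Then $S(a,b)=\pm1$ if the chords cross, and $S(a,b)=0$ otherwise. Moreover $S(b,a)=-S(a,b)$, and reversing either chord changes the sign.

\begin{lemma}\label{signs}
Let $\mathcal A$ and $\mathcal B$ be finite families of oriented chords, all endpoints being distinct. Suppose that no two chords of the same family cross. Then there are vectors $x_c$ in a Euclidean space, with $|x_c|\le1$, such that
$$
\langle x_a,x_b\rangle\,S(a,b)=\frac{|S(a,b)|}{\sqrt8}\qquad\text{for all }a\in\mathcal A,\ b\in\mathcal B .
$$
\end{lemma}

\begin{proof}
Form the graph in which two chords are adjacent when they cross. It is bipartite. Only adjacent pairs matter, so we may assume that it is connected. We are also free to reverse a chord $c$, replacing $x_c$ by $-x_c$.

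Pick a chord $c_1$ and add a short auxiliary chord $c_0$ around one of its endpoints, crossing $c_1$ only. Let $L_j$ be the set of chords at graph distance $j$ from $c_0$. The graph is still bipartite, so crossing chords lie in consecutive layers. For $j\ge1$ let $P_j$ be the set of endpoints of the chords in $L_0\cup\dots\cup L_{j-1}$. We need two observations.

(1) A chord $c\in L_j$, $j\ge1$, crosses some chord of $L_{j-1}$. Hence $c_-$ and $c_+$ lie in different components of $\T\setminus P_j$.

(2) A chord $c\in L_{j+1}$, $j\ge1$, crosses no chord of the connected family $L_0\cup\dots\cup L_{j-1}$. So this whole family lies on one side of $c$. We orient $c$ so that the closure of $[c]$ lies in a single component of $\T\setminus P_j$.

Take orthonormal vectors indexed by the pairs $(j,J)$, where $J$ is a component of $\T\setminus P_j$. Write $e_j(x)$ for the vector with $x\in J$. Let $\sigma=1$ on $\mathcal A$ and $\sigma=-1$ on $\mathcal B$. For $c\in L_j$ define
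$$
x_c=\tfrac12\bigl(e_j(c_+)-e_j(c_-)\bigr)+\tfrac{\sigma(c)}{\sqrt2}\,e_{j-1}(c_+),
$$
omitting the last term when $j=1$. Then $|x_c|\le1$.

Suppose that $d\in L_j$ and $c\in L_{j+1}$ cross, where $j\ge1$. Exactly one endpoint of $d$ lies in $[c]$. By (2) it lies in the same component of $\T\setminus P_j$ as $c_+$, and by (1) the other endpoint does not. Therefore
$$
\langle x_d,x_c\rangle=\frac{\sigma(c)}{\sqrt8}\bigl\langle e_j(d_+)-e_j(d_-),\,e_j(c_+)\bigr\rangle=\frac{\sigma(c)}{\sqrt8}\,S(c,d).
$$
Whether $(c,d)=(a,b)$ or $(c,d)=(b,a)$, this equals $S(a,b)/\sqrt8$.
\end{proof}

\section{The Weighted Extension Theorem: Proof of Theorem \ref{weighted}}\label{pfweighted}

Let $\psi$ be a polygonal differential for a finite set $E'$, with $\int_\D|\psi|=1$. We first recall its trajectory structure, following \cite[\S\S9--11 and 14]{St}. Horizontal and vertical arcs are those on which $\eta$, respectively $\xi$, is constant. Apart from finitely many points, $\T$ consists of such arcs.

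Consider a Jordan domain in $\D$ whose closure avoids $E'$. Suppose that its boundary consists of horizontal and vertical arcs, and is smooth except for right-angled corners at points where $\psi\neq0$. Then
\begin{equation}\label{four}
\text{the domain has at least four corners.}
\end{equation}
This follows from Teichm\"uller's lemma \cite[Theorem 14.1]{St}, the Gauss--Bonnet formula for the metric $|\psi||dz|^2$. Indeed, the total curvature is $2\pi$, each corner contributes at most $\pi/2$, and the zeros contribute negatively.

Call a trajectory in $\D$ {\it regular} if it does not tend to a zero of $\psi$ or to a point of $E'$. All but finitely many are regular. By reflection $\psi$ is rational, with at most simple poles, so a regular ray that stays in $\D$ would be closed or recurrent. Either case gives a domain with at most two corners. Hence every regular trajectory is a cross-cut. It meets $\T$ orthogonally and closes up with its mirror image. The regular vertical trajectories therefore fill finitely many strips, halves of ring domains, each of which $\zeta$ maps onto a rectangle. The same is true of the horizontal ones.

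Thus the sets $\mathcal A$ and $\mathcal B$ of regular vertical and horizontal trajectories are finite unions of intervals, with measures $da=|d\xi|$ and $db=|d\eta|$. We orient the trajectories continuously on each interval, and regard them also as chords. By \eqref{four}, $a\in\mathcal A$ and $b\in\mathcal B$ meet at most once. If they do meet, then no component of $\T\setminus E'$ contains an endpoint of both, since that would give a domain with three corners. Consequently, if $\tau$ is a sense-preserving homeomorphism of $\T$ that fixes each point of $E'$, then $a$ still crosses the chord $\tau b=(\tau b_-,\tau b_+)$. The area element is $d\xi\,d\eta$, so we obtain
\begin{equation}\label{area}
\int_{\mathcal B}\int_{\mathcal A}|S(a,\tau b)|\,da\,db\ge\int_\D|\psi|=1 .
\end{equation}

For vector valued functions we sum $\E$ and $|\nabla\cdot|^2$ over the components.

\begin{lemma}\label{fold}
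For every such $\tau$ and every $\varepsilon>0$ there is a continuous $U:\overline\D\to\R^N$, locally Lipschitz in $\D$, such that
$$
\partial_\eta U=0\quad\text{and}\quad|\partial_\xi U|\le1\quad\text{a.e.},\qquad\E(U\circ\tau)\ge\tfrac18-\varepsilon .
$$
\end{lemma}

\begin{proof}
The kernel $s(a,b)=S(a,\tau b)$ is bounded. It is locally constant outside the set where $a$ and $\tau b$ share an endpoint. This set is null, since for each $b$ it contains at most two $a$.

Divide $\mathcal A$ and $\mathcal B$ into finitely many intervals of length less than $\delta$. Choose a representative in each, so that the endpoints of the chosen chords $a$ and $\tau b$ are all distinct. Let $s_\delta$ be the step function obtained by evaluating $s$ at the representatives. Then $s_\delta\to s$ in $L^1$ as $\delta\to0$.

Trajectories of the same family are disjoint, so Lemma \ref{signs} applies to the chosen chords. It gives step functions $x:\mathcal A\to\R^N$ and $y:\mathcal B\to\R^N$, bounded by $1$, with $\langle x,y\rangle s_\delta=|s_\delta|/\sqrt8$. By \eqref{area},
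\begin{equation}\label{corr}
\iint\langle x(a),y(b)\rangle\,s(a,b)\,da\,db\ge\frac1{\sqrt8}-2\|s-s_\delta\|_1 .
\end{equation}

Let $H_a$ be the component of $\overline\D\setminus\overline a$ that contains $[a]$, and define
$$
U(z)=\int_{\mathcal A}x(a)\,\chi_{H_a}(z)\,da .
$$
Each point lies on at most one $\overline a$, so $U$ is continuous on $\overline\D$. The trajectories that meet a path $\gamma$ have measure at most $\int_\gamma|d\xi|$. Hence $U$ is locally Lipschitz in $\D$. In each vertical strip it depends only on $\xi$, and $|\partial_\xi U|\le1$.

Let $W$ be the harmonic extension of $U\circ\tau$. Then
$$
W(b_+)-W(b_-)=\int_{\mathcal A}x(a)\,s(a,b)\,da .
$$
The left side of \eqref{corr} is therefore at most
$$
\int_{\mathcal B}|W(b_+)-W(b_-)|\,db\le\int_{\mathcal B}\int_b|\nabla W|\,|dz|\,db=\int_\D|\nabla W|\,|\psi|^{1/2}\le\E(U\circ\tau)^{1/2}.
$$
It remains to take $\delta$ small.
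\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted}]
Assume \eqref{test}. We claim that $M_E\le8$ for every finite $E$ with $\#E\ge4$. We may suppose that $M=M_E>1$. Take $f$ and $\psi$ from Theorem \ref{extremal}, with $\int_\D|\psi|=1$. The homeomorphism $\tau=f\circ h^{-1}$ of $\T$ fixes each point of $E'=h(E)$. Let $U$ be given by Lemma \ref{fold} and put $u=U\circ f$.

The components of $u$ belong to $\mathcal U$. Moreover $u\circ h^{-1}=U\circ\tau$ on $\T$, and $|\nabla u|\le|\nabla(\xi\circ f)|$ a.e. Summing \eqref{test} over the components and using \eqref{small}, we get
$$
\frac18-\varepsilon\le\E(u\circ h^{-1})\le\int_\D w|\nabla u|^2\le\frac1M\int_\D|\psi\circ f|\,J(z,f)=\frac1M .
$$
This proves the claim.

Thus for each $n\ge2$ some $f_n\in\mathcal F(8w)$ agrees with $h$ at the $2^n$-th roots of unity. By Lemma \ref{normal} a subsequence converges uniformly to an element of $\mathcal F(8w)$. This is an extension of $h$.
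\end{proof}

Corollary \ref{const} follows by taking $w\equiv A$ and using Dirichlet's principle.

\section{Exponential Distortion: Proof of Theorem \ref{david}}\label{pfdavid}

Write $\ell(z)=\log\frac e{1-|z|}$. Since $e^{p\ell}$ is integrable for $p<1$, (c) implies (a).

\smallskip
{\it (a) implies (b).} It suffices to consider real $\varphi$. Let $u$ be its harmonic extension. As $|\nabla u|^2$ is subharmonic, its value at $z$ is at most its mean over $B(z,(1-|z|)/2)$. Lemma \ref{necessary} and Fubini's theorem give
$$
\E(\varphi\circ h^{-1})\le9\int_\D|\nabla u(z)|^2\Bigl(\frac1{|B_z|}\int_{B_z}K(\cdot,f)\Bigr)\,dm(z),\qquad B_z=B(z,1-|z|).
$$
By Jensen's inequality the inner mean is at most $p^{-1}\log\bigl(|B_z|^{-1}\int_\D e^{pK}\bigr)\le C\ell(z)$. Finally,
$$
\int_\D\ell\,|\nabla u|^2=2\pi\sum_n|n|\Bigl(1+\sum_{j=1}^{2|n|}\frac1j\Bigr)|\hat\varphi(n)|^2 ,
$$
and (b) follows.

\smallskip
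{\it (b) implies (c).} We may assume $A\ge1$. By Fej\'er means and Fatou's lemma, (b) holds for all continuous $\varphi$.

Let $u\in\mathcal U$ satisfy $\int\ell|\nabla u|^2<\infty$, and let $u_n(r)$ be its Fourier coefficients on the circle $|z|=r$. For $n\ne0$ put $J=[1-\frac1{2|n|},1]$. Then
$$
|u_n(1)|^2\le\frac2{|J|}\int_J|u_n|^2\,dr+2|J|\int_J|u_n'|^2\,dr .
$$
On $J$ we have $r\ge1/2$ and $\ell\ge\log(1+|n|)$. Hence
$$
|n|\log(1+|n|)\,|u_n(1)|^2\le8\int_J\Bigl(|u_n'|^2+\frac{n^2}{r^2}|u_n|^2\Bigr)\ell\,r\,dr .
$$
Summing over $n$ and using (b), we obtain \eqref{test} with $w=8A\ell$.

It remains to check that $\ell$ is admissible. The arc $\D\cap\partial B(x,t)$ consists of the points $z=x(1-te^{i\theta})$ with $|\theta|<\theta_0=\arccos(t/2)$. On it
$$
1-|z|\ge t(\cos\theta-\cos\theta_0)\ge t(\theta_0-|\theta|)/\pi .
$$
So we may take $\omega(t)=Ct\log(e/t)$. Theorem \ref{weighted} now gives an extension with $K(z,f)\le64A\,\ell(z)$. \qed

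\section{Integrable Distortion: Proof of Theorem \ref{lp}}\label{pflp}

In this section constants depend only on $p$. Note that $q>2$ and that $q/2$ is the exponent conjugate to $p$. By the trace theorem, density and Fatou's lemma, \eqref{lpcond} is equivalent, after a change of the constant, to
\begin{equation}\label{lq}
\E(u\circ h^{-1})\le A\,\|\nabla u\|_{L^q(\D)}^2\qquad\text{for all real }u\in W^{1,q}(\D).
\end{equation}
Its necessity follows from Lemma \ref{necessary} and H\"older's inequality.

For the sufficiency we first find a weight, by Maurey's factorization argument \cite{Ma}.

\begin{lemma}\label{maurey}
If \eqref{lq} holds, then there is $w_0\ge0$ with $\|w_0\|_p\le CA$ such that $\E(u\circ h^{-1})\le\int_\D w_0|\nabla u|^2$ for all real $u\in W^{1,q}(\D)$.
\end{lemma}

\begin{proof}
Apply \eqref{lq} to $\sum\pm u_i$ and average over the signs. Khinchin's inequality gives
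$$
\sum_i\E(u_i\circ h^{-1})\le CA\,\Bigl\|\sum_i|\nabla u_i|^2\Bigr\|_{q/2}.
$$
Let $\mathcal C$ be the set of $v\in L^{q/2}$ such that $v\ge\sum|\nabla u_i|^2$ for some finite family with $\sum\E(u_i\circ h^{-1})=1$. It is convex and misses the open ball of radius $1/(CA)$. By the Hahn--Banach theorem there is $w_0$ with $\|w_0\|_p\le CA$ and $\int w_0v\ge1$ on $\mathcal C$. Since $\mathcal C$ is stable under addition of nonnegative functions, $w_0\ge0$.
\end{proof}

A weight in $L^p$ need not be admissible, and Lemma \ref{normal} may then fail. We therefore treat bi-Lipschitz boundary maps first, and build the general extension in layers.

\begin{lemma}\label{bilip}
If $h$ is bi-Lipschitz and satisfies \eqref{lq} with $A\ge1$, then it has a quasiconformal extension with $\|K(\cdot,f)\|_p\le CA$. Here $C$ does not depend on the bi-Lipschitz constant.
\end{lemma}

\begin{proof}
There is $L<\infty$ with $\E(u\circ h^{-1})\le L\int|\nabla u|^2$ for $u\in\mathcal U$. Take a smooth probability density $\varrho$ with compact support in $\D$. For $u\in\mathcal U$ with finite Dirichlet integral and small $\varepsilon$, put
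$$
u_\varepsilon(z)=\int u\bigl((1-\varepsilon)z+\varepsilon y\bigr)\varrho(y)\,dm(y).
$$
This function is smooth on $\overline\D$. By Lemma \ref{maurey} and Jensen's inequality, $\E(u_\varepsilon\circ h^{-1})\le\int w_1|\nabla u|^2$, where
$$
w_1(y)=\varepsilon^{-2}\int_\D w_0(z)\,\varrho\Bigl(\frac{y-(1-\varepsilon)z}\varepsilon\Bigr)\,dm(z).
$$
The function $w_1$ is bounded and continuous, and $\|w_1\|_p\le CA$.

Multiply $u-u_\varepsilon$ by a radial cutoff that equals $1$ on $\T$, vanishes for $|z|\le1-\varepsilon$ and has gradient $O(1/\varepsilon)$. The Poincar\'e inequality at scale $\varepsilon$ then gives
$$
\E\bigl((u-u_\varepsilon)\circ h^{-1}\bigr)\le CL\int_{1-C\varepsilon<|z|<1}|\nabla u|^2 .
$$
So \eqref{test} holds with $w=1+2w_1+CL\chi$, where $0\le\chi\le1$ is a continuous function that equals $1$ on this annulus and vanishes for $|z|\le1-2C\varepsilon$. For small $\varepsilon$ we have $\|w\|_p\le CA$. Apply Theorem \ref{weighted}.
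\end{proof}

Now let $h$ be any homeomorphism satisfying \eqref{lq}. We pass to the upper half-plane by the covering $z\mapsto e^{iz}$. Then $h$ becomes an increasing homeomorphism of $\R$ that commutes with translation by $2\pi$. The weight $1+w_0$ becomes a periodic function $w$ with $w^p$ integrable over $(0,2\pi)\times(0,1)$.

We consider only intervals $J$ so short that $5J$ and $h(5J)$ have length at most $1$. Let $h_J$ be the affine map that agrees with $h$ at the endpoints of $J$. Put
$$
m(J)=\|w\|_{L^p(5J\times(0,5|J|))}\ge|J|^{2/p},\qquad N_J(\varphi)^q=\int_J\int_J\frac{|\varphi(s)-\varphi(t)|^q}{|s-t|^q}\,ds\,dt,
$$
$$
\|\beta\|_J^2=\int_J\int_J\frac{|\beta(s)-\beta(t)|^2}{|s-t|^2}\,ds\,dt+\int_J\frac{\beta(t)^2}{\dist(t,\partial J)}\,dt .
$$
If $I$ is partitioned into intervals $J$, then
\begin{equation}\label{add}
\|\beta\|_I^2\le C\sum_J\|\beta\|_J^2 .
\end{equation}
To see this, use $|\beta(s)-\beta(t)|^2\le2\beta(s)^2+2\beta(t)^2$ when $s$ and $t$ lie in different intervals.

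Let $T(I)=\{x+iy:\ x\in I,\ 0\le y\le\dist(x,\partial I)\}$ be the triangle over $I$.

\begin{lemma}\label{tent}
Partition $I$ into equal intervals $J$, and let $h_*=h_J$ on each $J$. Then there is a homeomorphism $f_I:T(I)\to T(h(I))$, quasiconformal in the interior, with the following properties. It equals $h_*$ on the base, it is a similarity on the union of the two upper sides, and $\|K(\cdot,f_I)\|_{L^p(T(I))}\le Cm(I)$.
\end{lemma}

\begin{proof}
We first show that, for any of our intervals $J$ and any continuous $\varphi$,
\begin{equation}\label{star}
\|\varphi\circ h^{-1}-\varphi\circ h_J^{-1}\|_{h(J)}^2\le Cm(J)N_J(\varphi)^2 .
\end{equation}
Let $J=[s_0,s_1]$ and $t_0=h(s_0)$. Extend $\varphi-\varphi(s_0)$ by even reflection in $s_1$, and then by zero, to a function $\tilde\varphi$ supported in $[s_0,s_0+2|J|]$. Since $q>2$, the fractional Hardy inequality gives $N_\R(\tilde\varphi)\le CN_J(\varphi)$. Hence $\tilde\varphi$ is the trace of a function $u$ supported over $5J$, below height $|J|$, with $\|\nabla u\|_q\le CN_J(\varphi)$. Regard these as functions on the circle and the disk. Lemma \ref{maurey} and H\"older's inequality give
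$$
\E(\tilde\varphi\circ h^{-1})\le Cm(J)N_J(\varphi)^2 .
$$
The function $\tilde\varphi\circ h^{-1}$ vanishes on $[t_0-|h(J)|,t_0]$. So the double integral for $\E$ bounds, up to a constant, both
$$
\int_{h(J)}\int_{h(J)}\frac{|\varphi(h^{-1}s)-\varphi(h^{-1}t)|^2}{|s-t|^2}\,ds\,dt\quad\text{and}\quad\int_{h(J)}\frac{|\varphi(h^{-1}t)-\varphi(s_0)|^2}{t-t_0}\,dt .
$$
The right endpoint is treated symmetrically. The same bounds hold with $h_J$ in place of $h$: by affine invariance this is the case $h=\mathrm{id}$, $w=1$. Subtracting gives \eqref{star}.

Next let $\beta=\varphi\circ h_*^{-1}-\varphi\circ h_I^{-1}$. Add and subtract $\varphi\circ h^{-1}$, and use \eqref{add} and \eqref{star}. This yields
$$
\|\beta\|_{h(I)}^2\le Cm(I)N_I(\varphi)^2+C\sum_Jm(J)N_J(\varphi)^2\le Cm(I)N_I(\varphi)^2 .
$$
The last step is H\"older's inequality, with $\sum m(J)^p\le5m(I)^p$ and $\sum N_J^q\le N_I^q$.

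Let $\Sigma:T(I)\to T(h(I))$ be the similarity that extends $h_I$. Let $k$ be the bi-Lipschitz boundary map equal to $h_*$ on the base and to $\Sigma$ elsewhere. For $v\in W^{1,q}(T(I))$ and $\varphi=v|_I$ we have
$$
v\circ k^{-1}=v\circ\Sigma^{-1}+\beta\qquad\text{on }\partial T(h(I)),
$$
where $\beta$ is extended by zero. By the trace inequalities, the $H^{1/2}$ double integral of this function is at most
$$
C\|\nabla v\|_2^2+C\|\beta\|^2_{h(I)}\le Cm(I)\|\nabla v\|_q^2 .
$$
Rescale both triangles to unit size and map them to $\overline\D$ by one fixed bi-Lipschitz map. Then $k$ satisfies \eqref{lq} with $A=Cm(I)|I|^{-2/p}$. Apply Lemma \ref{bilip} and scale back.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lp}]
Choose nested periodic grids $E_n=\delta_n\mathbb Z$, $n\ge1$, with $\delta_1$ small and
$$
\int_0^{2\pi}\int_0^{5\delta_n}w^p\,dy\,dx\le8^{-np}.
$$
Let $h_n$ be the piecewise affine interpolant of $h$ on $E_n$. Put $d_n=\dist(\cdot,E_n)$ and $d_n'=\dist(\cdot,h(E_n))$. Define the layers
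$$
P_n=\{x+iy:\ 2^{-n-1}d_{n+1}(x)\le y\le2^{-n}d_n(x)\},
$$
and define $P_n'$ in the same way from the $d_n'$.

Let $B_n$ map $P_n$ onto $\{0\le y\le d_n(x)\}$, affinely and increasingly on each vertical segment. Since $d_{n+1}\le d_n$, the second coordinate of $B_n^{-1}$ has $y$-derivative between $2^{-n-1}$ and $2^{-n}$, and $x$-derivative $O(2^{-n})$. So $B_n^{-1}$ has distortion at most $C2^n$ and Jacobian at most $1$. Define $B_n'$ on $P_n'$ likewise.

Over each interval $I$ of the grid $E_n$ put
$$
f=(B_n')^{-1}\circ f_I\circ B_n\qquad\text{on }P_n .
$$
Here $f_I$ is given by Lemma \ref{tent} for the partition $E_{n+1}$, and is chosen periodically. On the upper boundary of $P_n$ the map $f$ acts on the abscissa by $h_n$, and on the lower boundary by $h_{n+1}$. So consecutive layers match. On $P_0=\{y\ge d_1(x)/2\}$ use the bi-Lipschitz map
$$
(x,y)\mapsto\bigl(h_1(x),\ y-\tfrac12d_1(x)+\tfrac12d_1'(h_1(x))\bigr).
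$$

The pieces are locally finite in the open half-plane and meet along polygonal lines. Hence $f$ is a locally quasiconformal homeomorphism of the open half-plane. Over one period,
$$
\sum_{n\ge1}\int_{P_n}K(z,f)^p\le C\sum_n4^{np}\sum_Im(I)^p\le C\sum_n4^{np}8^{-np}<\infty .
$$

For each $n$, the map $f$ is continuous on the closed set $P_0\cup\dots\cup P_{n-1}$ and equals $h$ at its real points. It maps the remaining region over each interval $I$ of $E_n$ into $T(h(I))$. The diameters of these triangles tend to zero, so $f$ extends continuously by $h$. Returning to the disk, where the origin is removable, we obtain a continuous bijection of $\overline\D$. It is an extension of $h$ with $K(\cdot,f)\in L^p(\D)$.
\end{proof}

\section{An Application to Quasiconformal Reflections}\label{refl}

Let $\Gamma$ be a quasicircle with complementary domains $\Omega_\pm$. For $\varphi\in C(\Gamma)$ let $\E_\pm(\varphi)$ be the Dirichlet integrals of its two harmonic extensions. Let $A_\Gamma$ be the least constant such that $\E_-\le A_\Gamma\E_+$ and $\E_+\le A_\Gamma\E_-$. In terms of the least nontrivial Fredholm eigenvalue $\lambda$ of $\Gamma$, one has $A_\Gamma=(\lambda+1)/(\lambda-1)$; see \cite{Sc}.

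Let $Q_\Gamma$ be the least maximal dilatation of a quasiconformal reflection in $\Gamma$. Ahlfors \cite{Ah1} proved that $A_\Gamma\le Q_\Gamma$. This inequality can be reversed up to an absolute constant.

\begin{theorem}
For every quasicircle, $A_\Gamma\le Q_\Gamma\le8A_\Gamma$.
\end{theorem}

\begin{proof}
Take a conformal map $\Phi_+:\D\to\Omega_+$ and an anticonformal map $\Phi_-:\D\to\Omega_-$. Then $h=\Phi_-^{-1}\circ\Phi_+$ is a sense-preserving homeomorphism of $\T$, and $\E(\varphi\circ h^{-1})\le A_\Gamma\E(\varphi)$. Corollary \ref{const} gives an $8A_\Gamma$-quasiconformal extension $f$. The map $\Phi_-\circ f\circ\Phi_+^{-1}$ sends $\Omega_+$ onto $\Omega_-$ and is the identity on $\Gamma$. Extended by its inverse, it is the required reflection.
\end{proof}

We do not know the best constant that can replace $8$, here or in Theorem \ref{weighted}.

\end{document}
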